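\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Exa}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{dx\wedge dy\wedge dz}

\begin{document}

\title{Helicity is the only continuous invariant of incompressible flows in H\"older and energy norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $Q$ be a compact connected oriented 3--manifold, possibly with boundary, carrying a volume form $\mu$. Denote by $\cB$ the space of smooth closed 2--forms on $Q$ whose pullback to $\partial Q$ is zero. The formula $B=i_X\mu$ identifies $\cB$ with the space of divergence-free fields $X$ tangent to the boundary. Let $\cD$ be the group of diffeomorphisms joined to the identity by an isotopy supported in the interior of $Q$, and let $\cD_\mu$ be the subgroup given by volume-preserving isotopies. We prove that a $\cD_\mu$--invariant functional is a function of flux and helicity as soon as it is continuous on the energy space $L^2$ or, for closed $Q$, on the H\"older space $C^\alpha$ for some $\alpha<1$. The statement is global, and the functional is not assumed to have a derivative. The exponent is sharp: the statement fails in $C^1$.

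\section{Examples of $\cD_\mu$--invariant functionals on the set $\cB$ of incompressible flows}

\begin{Def}\label{def:hel}
(A) The \emph{flux} of $B\in\cB$ is its class in $H^2(Q,\partial Q;\RR)$. The forms with the same flux as $B$ are the forms $B+dA$, where the 1--form $A$ pulls back to zero on $\partial Q$. For such $A$ put
$$
c(B,A):=\int_QA\wedge(2B+dA).
$$
By the Stokes formula,
\begin{equation}\label{eq:cocycle}
c(B,A+A')=c(B,A)+c(B+dA,A').
\end{equation}

(B) The \emph{helicity} of an exact form $B=dA_0\in\cB$ is $\cH(B):=\int_QA_0\wedge B$. When $\partial Q\ne\varnothing$, the periods of $A_0$ on the boundary are normalized as in \cite[Definition 1]{K16}. We only need the identity $\cH(B+dA)-\cH(B)=c(B,A)$, which holds for each of these normalizations.
\end{Def}

\begin{Exa}[plugs]\label{exa:plug}
A \emph{flow box} of $B$ is a positively oriented chart $\Pi\times[-1,1]$ in the interior of $Q$, with $\Pi$ an open rectangle, in which $B=dx\wedge dy$. A \emph{plug} is a form $B+dA$ such that $A$ has compact support in the open box and $dz\wedge(B+dA)>0$ there. Following its field lines from bottom to top gives an element $h$ of the group $\Ham(\Pi)$ of compactly supported area-preserving diffeomorphisms of $\Pi$, and every $h$ arises in this way.

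Two plugs with the same $h$ differ by a diffeomorphism that preserves $z$ and is supported in the box. It lies in $\cD$, because the group of compactly supported diffeomorphisms of $\Pi$ is contractible \cite{Smale}. We write $B\#h$ for any of these plugs. With a suitable normalization of the Calabi homomorphism $\Cal:\Ham(\Pi)\to\RR$, one has $c(B,A)=\Cal(h)$ \cite{GG}. For instance, $A=sH(x,y)\chi(z)\,dz$ with compactly supported $H$ and $\chi$ gives a plug for every $s\in\RR$, and $c(B,A)=2s\int H\chi$.
\end{Exa}

\begin{Exa}\label{exa:C1}
Let $\partial Q=\varnothing$. For $B=i_X\mu$, let $J(B)$ be the maximum of $|\det DX|$ over the zeros of $X$, and put $J(B)=0$ if there are no zeros. This functional is $\cD_\mu$--invariant. It is not determined by flux and helicity: one can increase $J$ by changing $B$ in a ball and then restore the helicity by a plug, which does not affect the zeros.
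\end{Exa}

\section{Continuous functionals on $\cB$ and self-similar sieves}

\begin{Def}\label{def:cont}
A functional $I:\cB\to\RR$ is \emph{continuous in} $C^\alpha$ (in $L^p$) if it extends continuously to the completion of $\cB$ in this norm.
\end{Def}

It suffices, for example, that $I$ be uniformly continuous on bounded sets. If $I$ is invariant, so is its extension, which we again denote by $I$.

\begin{Exa}\label{exa:cont}
Flux and helicity are continuous in $C^\alpha$ for $\alpha\ge0$ and in $L^p$ for $p\ge3/2$. The functional $J$ of Example~\ref{exa:C1} is continuous in $C^1$: it is upper semicontinuous by compactness, and lower semicontinuous because nondegenerate zeros persist.
\end{Exa}

Fix $\alpha\in[0,1)$. Unless stated otherwise, convergence of forms means convergence in $C^\alpha$. We shall often use two standard facts about a connected open 3--manifold $W$.
\begin{itemize}
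\item \emph{Moser's theorem} \cite{Moser}. If the difference of two volume forms has compact support in $W$ and zero integral, then they are related by a compactly supported isotopy of $W$.
\item \emph{The disc theorem} \cite{Palais}. Any two families of the same finite number of disjoint, positively oriented embeddings of a closed ball or cube in $W$ are related by a compactly supported isotopy.
\end{itemize}

Put $K=[-1,1]^3$. Fix a smooth nondecreasing function $g:\RR\to\RR$ such that $g(x+2)=g(x)+2$, $g=-1$ on $[-1,-\frac12]$, $g=1$ on $[\frac12,1]$ and $g'>0$ on $(-\frac12,\frac12)$. The form
$$
T:=dg(x)\wedge dg(y)
$$
on $K$ is a straight flux tube surrounded by zero field. Let $M:=[-\frac12,\frac12]^2\times[-\frac18,\frac18]$ be its middle segment. We now construct a H\"older form that is a limit both of deformations of this tube and of forms in which $M$ has been detached from the rest of the tube.

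\begin{Lem}[the sieve]\label{lem:sieve}
There is a compact set $Y\subset\operatorname{int}K$, disjoint from $\{x\le\frac12,\ |z|\le\frac18\}$, and for each $k\ge0$ there are
\begin{itemize}
\item a smooth function $V_k$ on $K$, nondecreasing in $y$ and equal to $g(y)$ outside $Y$,
\item a diffeomorphism $\Theta_k$, isotopic to the identity with support in $Y$,
\item a smooth closed 2--form $T_k'$ equal to $T$ outside $Y$,
\item a smooth closed ball $D_k\subset\operatorname{int}K$ with $M\subset\operatorname{int}D_k$,
\end{itemize}
with the following properties.

{\rm(A)} The forms $T_k:=\Theta_{k*}(dg(x)\wedge dV_k)$ and $T_k'$ converge to the same limit $T_\infty$.

{\rm(B)} The form $T_k'$ vanishes near $\partial D_k$ and near a segment that joins $\partial D_k$ to the face $x=-1$ outside $D_k$.
\end{Lem}

\begin{proof}
\emph{The horseshoe.} In the $(x,z)$--plane, embed a square with coordinates $(s,t)\in[-1,1]^2$ as a thin horseshoe. It starts at $x=-\frac34$ near the height $z=-\frac12$, runs to the right, turns within $0.6<x<1$, and returns to $x=-\frac34$ near the height $z=\frac12$. On both arms let $x$ depend on $s$ only. Then $g(x)=b(s)$ on the horseshoe, where $b=-1$ near $s=\pm1$. Multiply this embedding by an increasing embedding of the $y$--interval $[-1,1]$ in $(-1,1)$ that is the identity on $[-\frac12,\frac12]$. We obtain an embedded cube $Y$ with coordinates $(s,y,t)\in K$. In these coordinates $T$ becomes the pair of antiparallel tubes
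$$
S_0:=db(s)\wedge dg(y).
$$
Close up the centre line $t=0$ of the horseshoe by an arc in $-1<x<-\frac34$. Multiply the enclosed disc by a $y$--interval slightly longer than that of $Y$, and round the edges. This gives a ball $D_0$ containing $M$. Its boundary meets $Y$ in the square $t=0$, and $T$ vanishes near the rest of $\partial D_0$. All further changes take place in $Y$, which we identify with $K$ by means of $(s,y,t)$.

\emph{Slicing.} Let $l$ be a large integer. Choose increasing affine maps $a_j$, $1\le j\le l^3$, of $[-1,1]$ onto disjoint subintervals of $(-\frac12,\frac12)$. Let $g_1$ be the smooth staircase that rises from $-1$ to $1$, is locally constant off these subintervals, and satisfies $g_1\circ a_j=c_j+l^{-3}g$ with constants $c_j$. Let $\xi:[-1,1]\to(-1,1)$ be an increasing embedding that is the identity on an open interval containing $\supp b'$. The maps
$$
p_j(s,y,t):=(\xi(s),a_j(y),t/2)
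$$
embed $K$ in its interior. We call their disjoint images the \emph{slices}.

Take a cutoff function $0\le\kappa(s,t)\le1$, supported in the open square and equal to $1$ on $\xi([-1,1])\times[-\frac12,\frac12]$. Put $W_0=g(y)$ and $W_1=(1-\kappa)g(y)+\kappa g_1(y)$. Define $W_{k+1}$ to be $W_1$ outside the slices and by $W_{k+1}\circ p_j=c_j+l^{-3}W_k$ on them. Each $W_k$ is smooth, nondecreasing in $y$, and equal to $g(y)$ near $\partial K$. We set $V_k=W_k$ on $Y$. The forms $S_k:=db\wedge dW_k$ satisfy
\begin{equation}\label{eq:rec}
S_{k+1}=S_1\ \text{ outside the slices},\qquad p_j^*S_{k+1}=l^{-3}S_k .
\end{equation}

Next, let $\zeta(t)$ vanish near $0$ and equal $1$ near $\pm1$, and put
$$
S_0':=d\big(\zeta(t)(b(s)+1)\big)\wedge dg(y).
$$
This form equals $S_0$ near $\partial K$, but its two tubes are joined by a U-turn on either side of $t=0$. Define $S_{k+1}'$ as in \eqref{eq:rec}: it is $S_1$ outside the slices, and $p_j^*S'_{k+1}=l^{-3}S'_k$. The support of $S_1$ meets the plane $t=0$ only in the interiors of the slices, and each $p_j$ preserves this plane. By induction, every $S_k'$ vanishes near $t=0$.

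\emph{Repacking.} The interior of $K$ contains $l^3$ disjoint cubes $q_j(K)$, where $q_j(u)=u/(2l)+\mathrm{const}$. The disc theorem gives a diffeomorphism $\theta$, isotopic to the identity with support in $\operatorname{int}K$, such that $\theta\circ p_j=q_j$ for all $j$. For a form $R$ equal to $S_0$ near $\partial K$, let $\Psi R$ equal $l^{-3}q_{j*}R$ on $q_j(K)$ and $\theta_*S_1$ elsewhere. Put $\Theta_0=\id$ and $\Theta_{k+1}=\widetilde\Theta_k\circ\theta$, where $\widetilde\Theta_k$ is $q_j\Theta_kq_j^{-1}$ on $q_j(K)$ and the identity elsewhere. Induction on $k$ gives
$$
\Theta_{k*}S_k=\Psi^kS_0,\qquad \Theta_{k*}S_k'=\Psi^kS_0' .
$$
We set $T_k'=\Psi^kS_0'$ on $Y$ and $D_k=\Theta_k(D_0)$. Then (B) holds, with a segment of the $x$--axis.

The operator $\Psi$ multiplies the sup norm of a difference $R-R'$ by $l^{-3}(2l)^2$, and the sup norm of its gradient by $l^{-3}(2l)^3$. By interpolation, for smooth $R$ and $R'$,
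$$
\|\Psi^kR-\Psi^kR'\|_{C^\alpha}\le C(R,R')\,\big(2^{2+\alpha}l^{\alpha-1}\big)^k .
$$
Choose $l$ so that $2^{2+\alpha}l^{\alpha-1}<1$. Taking $(R,R')=(\Psi S_0,S_0)$ and then $(R,R')=(S_0',S_0)$, we obtain (A).
\end{proof}

\begin{Def}\label{def:array}
An \emph{array} $\cA\subset\RR^3$ is a rectangular block of translates $K_i$ of $K$ by vectors from $(2\ZZ)^2\times\{0\}$. We transport the objects of Lemma~\ref{lem:sieve} to each $K_i$, adding to $V_k$ the $y$--coordinate of its centre. Extend the map $(g(x),V_k,z)$ from $\cA$ to a map $\sigma_k:\RR^3\to\RR^3$ as follows. First change $y$, and then $x$, by a function nondecreasing in that variable, cutting off to the identity within distance $2$ of $\cA$ with fixed profiles. If $B$ is a constant multiple of $dx\wedge dy$ on this neighbourhood of $\cA$, its \emph{sieves} are the forms
$$
B_k:=\Theta_{k*}\sigma_k^*B,\qquad B_\infty:=\lim B_k .
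$$
\end{Def}

The map $\sigma_k$ preserves $z$ and satisfies $\sigma_k^{-1}(\operatorname{int}\cA)\subset\cA$. Outside $\cA$ it does not depend on $k$, and its derivatives there are bounded independently of the size of $\cA$. It is a $C^\infty$--limit of diffeomorphisms that are isotopic to the identity in a fixed neighbourhood of $\cA$: replace each of its two factors by a convex combination with the identity. On each $K_i$ the form $B_\infty$ is the same constant multiple of $T_\infty$.

\section{Main result}

Arnold and Khesin \cite[\S I.9]{AK} conjectured that helicity is the only Casimir of three-dimensional hydrodynamics. After earlier results of Serre \cite{Serre} and Kudryavtseva \cite{K14}, versions of this were proved by Kudryavtseva \cite{K16}, by Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT}, and by Khesin, Peralta-Salas and Yang \cite{KPY}. These three papers assume that the derivative of the functional is given by a density that depends continuously on the field, and they study this density through first integrals. For functionals that are merely continuous, Cardona, Chaidez and Torres de Lizaur \cite{CCT} showed that uniqueness fails on nonvanishing fields in the $C^1$--topology. We show that it holds in every H\"older space below $C^1$.

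\begin{Thm}
Let $I:\cB\to\RR$ be a $\cD_\mu$--invariant functional. Suppose that one of the following holds:

{\rm(A)} $\partial Q=\varnothing$ and $I$ is continuous in $C^\alpha$ for some $\alpha\in[0,1)$;

{\rm(B)} $I$ is continuous in $L^p$ for some $p\in[1,\infty)$.

\noindent Then, on the set of forms with a given flux, $I$ is a function of the helicity if these forms are exact, and is constant otherwise.

{\rm(C)} Let $\partial Q=\varnothing$. Every $\cD_\mu$--invariant functional on $\Omega^1(Q)/d\Omega^0(Q)$ that is continuous in $C^{1,\alpha}$ for some $\alpha\in(0,1)$ is a function of the helicity $\int_QA\wedge dA$.
\end{Thm}

Part (A) applies to every weaker norm, such as $H^s$ with $s<1$, and by Examples~\ref{exa:C1} and \ref{exa:cont} it is false in $C^1$. Part (B) with $p=2$ says that flux and helicity are the only frozen-in quantities that are continuous on the space of magnetic fields of finite energy. These are the constraints retained in Taylor's relaxation theory \cite{Taylor}. Part (C) is the Casimir conjecture for continuous functionals of a $C^{1,\alpha}$ velocity field, with no condition on the homology of $Q$.

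Continuity at nonsmooth forms is essential for our proof. We claim nothing about functionals that are continuous only at smooth forms, nor about the density of orbits. The argument rests instead on the fact that the closures of different orbits can meet.

The sieve is in the spirit of the self-similar mixing flows of Depauw \cite{Depauw} and of Alberti, Crippa and Mazzucato \cite{ACM}. Lemma~\ref{lem:fold} below is an incompressible version of Whitney's example \cite{Whitney}. The use of plugs and the Calabi invariant to control helicity comes from \cite{GG}; see also \cite{ES}.

In Lemmas~\ref{lem:moves}--\ref{lem:plug}, $I$ is a $\cD_\mu$--invariant functional continuous in $C^\alpha$, and $Q$ may have boundary. This covers both (A) and (B). Call a volume form $\nu$ \emph{admissible} if it equals $\mu$ near $\partial Q$ and has the same total volume. By Moser's theorem, $\varphi^*\nu=\mu$ for some $\varphi\in\cD$, which is unique up to $\cD_\mu$ and can be chosen to depend smoothly on $\nu$. Put
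$$
I(B,\nu):=I(\varphi^*B).
$$
Then $I(\psi^*B,\psi^*\nu)=I(B,\nu)$ for all $\psi\in\cD$. For fixed $\nu$, this function is $C^\alpha$--continuous in $B$. For fixed smooth $B$, it is continuous under $C^\infty$--small changes of $\nu$ in a given compact subset of the interior.

\begin{Lem}\label{lem:moves}
{\rm(A)} Let $B\in\cB$, and let $f$ be a smooth function supported in the interior of $Q$. If $\nu$ and $\nu+d(fB)$ are admissible, then $I(B,\nu)=I(B,\nu+d(fB))$.

{\rm(B)} Suppose that a chart contains an array, and that on its cubes $K_i$
$$
B=aT_\infty+\delta_i,\qquad \nu=a'\,\vol+\omega_i .
$$
Here $a,a'$ are constants, and the closed 2--forms $\delta_i$ and the 3--forms $\omega_i$ are smooth and supported in $M$. Suppose also that $B$ is smooth outside the copies of $Y$. Then $I(B,\nu)$ does not change when the pairs $(\delta_i,\omega_i)$ are permuted among the cubes.
\end{Lem}

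\begin{proof}
(A) Put $\nu_t=\nu+t\,d(fB)$ and define $v_t$ by $i_{v_t}\nu_t=-fB$. The flow of $v_t$ carries $\nu_0$ to $\nu_1$. It preserves $B$, because $i_{v_t}B=0$.

(B) By continuity we may replace $T_\infty$ by $T_k'$ in every cube. It suffices to treat a transposition. Let $D$ and $D'$ be the copies of $D_k$ in the two cubes concerned. Now $B$ vanishes near $\partial D\cup\partial D'$ and, within the array, near the vertical faces of all cubes. So Lemma~\ref{lem:sieve}(B) gives an arc from $\partial D$ to $\partial D'$ near which $B=0$.

A thin neighbourhood $W$ of the union of $D$, $D'$ and this arc is an open ball, and $B=0$ on $W\setminus(D\cup D')$. By the disc theorem, some $\psi\in\cD$ supported in $W$ interchanges neighbourhoods of $D$ and $D'$ by translations. It transforms $B$ as required. It transforms $\nu$ as required except on a compact subset of the connected open set $W\setminus(D\cup D')$. Moser's theorem corrects the volume form in that set without affecting $B$.
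\end{proof}

A sieve cannot be produced from a flow box by volume-preserving maps, since it contains open sets of zero field. The next lemma gets around this. It folds a cross-section until the field near it is so weak that a sieve can be inserted there as a small perturbation.

\begin{Lem}\label{lem:fold}
Let $B\in\cB$. Suppose that $B=dx\wedge dy$ and $\nu=\vol$ on a layer $\Pi\times[-\eps,\eps]$, and let $\Pi'\subset\Pi$ be a compact rectangle. There are integers $N>m>1$ such that the following holds for every sufficiently small $r>0$. Put
$$
r_n=rN^{-n},\qquad L_n(x,y,z)=r_n(m^{-n}x,\,y,\,m^nz),\qquad a_n=m^{-n}r_n^2,
$$
so that $L_n^*B=a_n\,dx\wedge dy$. Let $\beta_n$ be a limit of smooth closed 2--forms supported in $\{|z|\le3\}\cap L_n^{-1}(\Pi'\times\RR)$, and suppose that $\sup_n\|\beta_n\|_{C^\alpha(\RR^3)}<\infty$. Then
$$
I\big(B+a_nL_{n*}\beta_n,\ \nu\big)\longrightarrow I(B,\nu).
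$$
\end{Lem}

\begin{proof}
\emph{One fold.} For large $m$, draw in the $(x,z)$--plane a serpentine $\gamma$ made of vertical segments and smoothed half-turns. Let it be symmetric about the origin and invariant under translation by $(\ell,0)$, with length $m\ell$ per period. With an integer $\ell$ independent of $m$, we can arrange that its 4--neighbourhood is an embedded strip, that its curvature $\varkappa$ satisfies $|\varkappa|\le\frac1{10}$, and that the derivatives of $\varkappa$ are bounded independently of $m$. Parametrize $\gamma$ by arc length, and let $\mathbf n$ be its unit normal. Then
$$
(e_1,e_2)(x,z):=\gamma(x)+u\,\mathbf n(x),\qquad\text{where }\ u-\tfrac12\varkappa(x)u^2=z,
$$
is an area-preserving embedding of the strip $|z|\le3$. Its first two derivatives, and the first derivative of its inverse, are bounded independently of $m$. Put $N=m\ell$ and
$$
e(x,y,z)=N^{-1}\big(e_1(x,z),\,y,\,e_2(x,z)\big),\qquad L(x,y,z)=N^{-1}(x/m,\,y,\,mz).
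$$

The map $e\circ L^{-1}$ preserves $y$. In the $(x,z)$--plane it embeds the strip $|z|\le3/\ell$ in the strip $|z|<3$, preserves area, and commutes with translation by $\ell/N$. By symmetry it leaves equal areas above and below its image. Apply isotopy extension and Moser's theorem on the quotient annulus. They show that $e\circ L^{-1}$ is the restriction of the time-one map of a Hamiltonian $H_t(x,z)$ periodic in $x$. After a cutoff, $H_t$ vanishes near $|z|=3$.

\emph{Iteration.} We define slabs $\Sigma_n=\Pi_n\times[-3,3]$ over rectangles $\Pi_n$. Let $L_0(\Pi_0)\subset\Pi$ be a fixed compact rectangle containing $\Pi'$ in its interior. Given $\Pi_n$, multiply $H_t$ by a cutoff function of $(x,y)$ with fixed profile, supported in $\Pi_n$ and equal to $1$ at distance at least $1$ from $\partial\Pi_n$. Its Hamiltonian flow in the planes $y=\mathrm{const}$ gives a volume-preserving diffeomorphism $\Lambda_n$. This map is supported in $\Sigma_n$, and its derivatives are bounded uniformly in $n$.

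Remove from $\Pi_n$ a margin of width $d$, and let $\Pi_{n+1}$ be the preimage of the rest under $L$. If $d=d(m)$ is large enough, then $\Lambda_n\circ L=e$ on $\Sigma_{n+1}$, and $e(\Sigma_{n+1})\subset\Sigma_n$. In the original coordinates the margins add up to at most $2dr$. So for small $r$, every $L_n(\Sigma_n)$ is contained in the layer and lies over all of $\Pi'$.

Put $F_0=\id$ and $F_{n+1}=F_n\circ L_n\Lambda_nL_n^{-1}$. These diffeomorphisms belong to $\cD$ and preserve $\nu$. Since $L_{n+1}=L_n\circ L$, the maps $E_n:=F_n\circ L_n$ satisfy $E_{n+1}=E_n\circ e$ on $\Sigma_{n+1}$. By the chain rule, on $\Sigma_n$,
$$
|DE_n|+|D^2E_n|\le C^{n+1}r_n,\qquad |(DE_n)^{-1}|\le C^{n+1}r_n^{-1},
$$
where $C$ does not depend on $m$. Hence, with a larger such $C$, every 2--form $\beta$ supported in $\Sigma_n$ satisfies
\begin{equation}\label{eq:small}
\|E_{n*}(a_n\beta)\|_{C^\alpha}\le C^{n+1}a_nr_n^{-2-\alpha}\|\beta\|_{C^\alpha}
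=Cr^{-\alpha}\big(C\ell^\alpha m^{\alpha-1}\big)^n\|\beta\|_{C^\alpha}.
\end{equation}
Fix $m$ so that $C\ell^\alpha m^{\alpha-1}<1$.

The difference $F_{n+1*}B-F_{n*}B$ has the form $E_{n*}(a_n\beta)$ with $\beta=\Lambda_{n*}(dx\wedge dy)-dx\wedge dy$. So by \eqref{eq:small} the forms $F_{n*}B$ converge to some $\widehat B$, and $I(\widehat B,\nu)=I(B,\nu)$. By \eqref{eq:small} again, the forms
$$
F_{n*}(B+a_nL_{n*}\beta_n)=F_{n*}B+E_{n*}(a_n\beta_n)
$$
converge to $\widehat B$ too. The lemma follows from the invariance and continuity of $I$.
\end{proof}

Call $B\in\cB$ \emph{generic} if all its zeros in the interior of $Q$ are nondegenerate. By transversality, generic forms are $C^\infty$--dense among the forms with any given flux.

\begin{Lem}\label{lem:vol}
The value $I(B,\nu)$ does not depend on the admissible form $\nu$. Consequently, $I$ is $\cD$--invariant.
\end{Lem}

\begin{proof}
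By continuity we may assume that $B$ is smooth and generic.

\emph{Step 1: moving volume from one group of field lines to another.} Fix a flow box of $B$, and a function $\chi(z)\ge0$ with integral $1$ supported in $(-1,-\frac12)$. For $\tau\in C_c^\infty(\Pi)$, put $\hat\tau=\tau\chi\,\vol$, and let $\tau_v$ be the translate of $\tau$ by a vector $v$. We claim that
\begin{equation}\label{eq:transfer}
I(B,\nu+\hat\tau)=I(B,\nu+\hat\tau_v)
\end{equation}
whenever $\tau\ge0$, the vector $v$ is parallel to a coordinate axis, $\supp\tau_v\subset\Pi$, the form $\nu$ is positive, and $\nu+\hat\tau$ is admissible.

Shrink $\Pi$ slightly, and change the coordinate $z$ near $z=0$ so that $\nu=\vol$ in a layer. Both volume forms in \eqref{eq:transfer} are standard in this layer. Choose a compact rectangle $\Pi'$ containing $\supp\tau\cup\supp\tau_v$ in its interior. In Lemma~\ref{lem:fold} take $r$ such that $|v|/2r$ is an integer.

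For large $n$, pass to the coordinates given by $L_n$. Choose an array whose base contains both supports in its interior and whose 2--neighbourhood lies over $\Pi'$. Let $B_k\to B_\infty$ be the corresponding sieves of $B$. The forms $a_n^{-1}L_n^*(B_\infty-B)$ are bounded in $C^\alpha$ independently of $n$. By Lemma~\ref{lem:fold}, it therefore suffices to prove \eqref{eq:transfer} for each large $n$ with $B_\infty$ in place of $B$.

Define a function $\eta(z)$ on the box as follows. It falls from $0$ to $-1$ with $\eta'=-\chi$, and stays at $-1$ up to the level $z=-\frac18$ of the new coordinates. It then increases monotonically to $0$ before the level $\frac18$, and vanishes from there on. Put $f=(\tau\circ\sigma_k)\,\eta$. Since $d\tau\wedge B=0$,
$$
d(f\,\sigma_k^*B)=(\tau\circ\sigma_k)\,d\eta\wedge\sigma_k^*B=-\hat\tau+\sum_i\omega_i .
$$
Here
$$
\omega_i=a_n\,\tau\big(g(x),g(y)\big)\,\eta'(z)\,T\wedge dz\ \ge\ 0
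$$
is supported in the copy of $M$ in $K_i$ and does not depend on $k$. The map $\Theta_k$ is the identity near the supports of $\hat\tau$ and of the $\omega_i$. Apply Lemma~\ref{lem:moves}(A) to the form $B_k$ and the function $f\circ\Theta_k^{-1}$, and let $k\to\infty$. This gives
$$
I(B_\infty,\nu+\hat\tau)=I\Big(B_\infty,\nu+\sum_i\omega_i\Big).
$$
The same holds for $\tau_v$. In the new coordinates $v\in(2\ZZ)^2$, so replacing $\tau$ by $\tau_v$ only permutes the $\omega_i$. Lemma~\ref{lem:moves}(B) now proves \eqref{eq:transfer}.

\emph{Step 2: changes away from the zeros.} Let $\nu$ be admissible, let $\tau$ and $v$ be as above, and let $\delta>0$ be small. For all large $q$, the forms
$$
\nu_j=\nu+j\delta(\hat\tau_{v/q}-\hat\tau),\qquad 0\le j\le q,
$$
satisfy $\nu_j-\delta\hat\tau>0$. Thus $I(B,\nu_j)=I(B,\nu_{j+1})$ by \eqref{eq:transfer}. Letting $q\to\infty$, we get $I(B,\nu)=I(B,\nu-\delta\,\partial_v\hat\tau)$.

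This applies to both $v$ and $-v$. Hence $I(B,\cdot)$ is constant on every segment of admissible forms parallel to $\partial_x\hat\tau$ or $\partial_y\hat\tau$. By Lemma~\ref{lem:moves}(A) the same is true for the directions $d(fB)$. Directions with this property form a vector space, as one sees by taking small steps. This space therefore contains every 3--form with zero integral that is compactly supported in a flow box. The set $\{B\ne0\}\cap\operatorname{int}Q$ is connected. By a partition of unity, the space contains every 3--form with zero integral that is compactly supported in this set.

\emph{Step 3: the zeros.} It remains to show that $I(B,\nu')=I(B,\nu)$ for nearby points $\nu,\nu'$ of an arbitrary segment of admissible forms. The support of $\nu'-\nu$ contains finitely many zeros of $B$. In coordinates centred at each of them, choose a local diffeomorphism $\varphi$ that is $C^1$--close to the identity and satisfies $\varphi(0)=0$ and $\varphi^*\nu'=\nu$. Put
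$$
\varphi_\rho(u)=u+\kappa(u/\rho)(\varphi(u)-u),
$$
where $\kappa$ is a fixed cutoff function equal to $1$ near $0$. For small $\rho$ these maps define an element $\varphi_\rho\in\cD$. The form $\varphi_\rho^*\nu'-\nu$ vanishes near the zeros of $\varphi_\rho^*B$. By Step 2,
$$
I(B,\nu')=I(\varphi_\rho^*B,\varphi_\rho^*\nu')=I(\varphi_\rho^*B,\nu).
$$
The form $\varphi_\rho^*B-B$ has size $O(\rho)$ and gradient $O(1)$, so it tends to zero in $C^\alpha$ as $\rho\to0$. This proves the first assertion.

Finally, for $\psi\in\cD$ we have $I(\psi^*B)=I(\psi^*B,\psi^*\mu)=I(B)$.
\end{proof}

In particular, $I(B\#h)$ is well defined.

\begin{Lem}\label{lem:plug}
If $\Cal(h)=0$, then $I(B\#h)=I(B)$ for every $B\in\cB$ and every flow box of $B$.
\end{Lem}

\begin{proof}
Fix $\Pi$. Let $\mathcal N$ be the set of all $h\in\Ham(\Pi)$ such that $I(B\#h)=I(B)$ for every $B$ and every flow box with base $\Pi$. Stacking plugs shows that $\mathcal N$ is a subgroup. Changing the coordinates of a box by an element of $\Ham(\Pi)$ shows that it is normal. By Banyaga's theorem \cite{Banyaga}, the group $\ker\Cal$ is simple. It therefore suffices to find one nontrivial element of $\mathcal N\cap\ker\Cal$.

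After a translation and a rescaling of the coordinates, the box contains an array of two cubes together with its 2--neighbourhood. Let $B+\delta$ be a plug with nontrivial return map $h_1$, where $\delta$ is supported in the part $|z|<\frac18$ of the open first cube. Let $\delta'$ be the translate of $\delta$ to the second cube, and let $h_2$ be the return map of $B+\delta'$.

The map $\sigma_k$ is a smooth limit of elements of $\cD$, and $\Theta_k\in\cD$. So Lemma~\ref{lem:vol} gives
$$
I(B+\delta)=I\big(\Theta_{k*}\sigma_k^*(B+\delta)\big)=I(B_k+\sigma_k^*\delta).
$$
The form $\sigma_k^*\delta=\sigma_0^*\delta$ is supported in $M$ and does not depend on $k$. Hence $I(B+\delta)=I(B_\infty+\sigma_0^*\delta)$, and likewise for $\delta'$. Choose an admissible volume form with constant density on the array. Then Lemma~\ref{lem:moves}(B) gives $I(B\#h_1)=I(B\#h_2)$.

This holds for every $B$. Apply it to $B\#h_1^{-1}$, using a flow box above that plug. We obtain $h_2h_1^{-1}\in\mathcal N$. This element is nontrivial, and its Calabi invariant is zero.
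\end{proof}

\begin{proof}[Proof of the theorem]
For generic $B$ and $u\in\RR$, put
$$
f_B(u):=I(B\#h),\qquad\text{where }\Cal(h)=u .
$$
For a given flow box, this is independent of $h$ by Lemma~\ref{lem:plug}. Two boxes with a common interior point give the same value. Indeed, $h$ can be supported in a thin tube through that point, and the two plugs then differ by sliding along field lines. Since $\{B\ne0\}\cap\operatorname{int}Q$ is connected, $f_B$ does not depend on the box. It is continuous by the last sentence of Example~\ref{exa:plug}. We shall show that
\begin{equation}\label{eq:main}
f_{B+dA}(u)=f_B\big(u+c(B,A)\big)
\end{equation}
whenever $B$ and $B+dA$ are generic and $A$ is supported in the interior of $Q$. By \eqref{eq:cocycle}, we may prove this by splitting $A$ into a sum and adding the summands one at a time.

\emph{Step 1.} If $B+dA$ is a plug, \eqref{eq:main} follows by stacking a second plug above it. Suppose next that none of the forms $B+s\,dA$, $0\le s\le1$, has a zero in $\supp A$. A fine partition of unity and a fine subdivision of $[0,1]$ write the passage from $B$ to $B+dA$ as a chain of $C^1$--small changes, each supported in a flow box of the current form. Each change is a plug, so \eqref{eq:main} holds again.

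\emph{Step 2.} Adding to $A$ the differential of a compactly supported function changes neither side of \eqref{eq:main}. Now let $\varphi_t$ be an isotopy in $\cD$ with velocity $v_t$, and put $A=\int_0^1\varphi_t^*(i_{v_t}B)\,dt$. Then $B+dA=\varphi_1^*B$, and $c(B,A)=0$ because $i_{v_t}B\wedge B=0$. In this case \eqref{eq:main} follows from the $\cD$--invariance of $I$.

\emph{Step 3.} Let $A$ be $C^\infty$--small and supported in a given compact subset of the interior. By Step 2, applied to a small isotopy, we may assume that $B+dA$ and $B$ have the same zeros. Then $dA$ vanishes at these zeros. By Step 2 again, we may assume that $A$ vanishes to second order at the finitely many zeros in its support, and is still small.

Let $A_\rho$ be obtained by cutting off $A$ in the balls of radius $\rho$ about these zeros. Near such a zero, $|dA_\rho|$ is at most a small multiple of the distance to it, uniformly in $\rho$. Since the zeros are nondegenerate, Step 1 applies to $A_\rho$. The form $dA_\rho-dA$ has size $O(\rho)$ and gradient $O(1)$, so it tends to zero in $C^\alpha$. Also $c(B,A_\rho)\to c(B,A)$. Computing $f_{B+dA_\rho}$ in a flow box away from the zeros, we obtain \eqref{eq:main} in the limit.

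\emph{Step 4.} For general $A$, join $0$ to $A$ by a path $A_s$ with supports in a fixed compact subset of the interior. Degenerate zeros have codimension $4$ in the space of 1--jets of closed 2--forms. By transversality we may assume that $B_s=B+dA_s$ never vanishes identically and is generic for all but finitely many $s$. By Step 3, the function
$$
s\longmapsto f_{B_s}\big(u-c(B,A_s)\big)
$$
is locally constant on the set of generic parameters. It extends continuously across the exceptional ones, because near any $s$ the flow box and the plug can be chosen to depend smoothly on $s$. Hence it is constant, and \eqref{eq:main} is proved.

\emph{Conclusion.} Put $u=0$ in \eqref{eq:main} and use the density of generic forms. We get
\begin{equation}\label{eq:final}
I(B+dA)=f_B\big(c(B,A)\big)
\end{equation}
for generic $B$ and every $A$ supported in the interior. In case (A) this covers all $A$. In case (B), let $A$ pull back to zero on $\partial Q$, and cut it off in a thin collar. This changes $dA$ by a bounded form supported in the collar, which is small in $L^p$, and it changes $c(B,A)$ by a small amount. So \eqref{eq:final} holds for this $A$ too.

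Every flux is realized by a generic $B$. If $B$ is exact, then $c(B,A)=\cH(B+dA)-\cH(B)$, and \eqref{eq:final} expresses $I$ as a function of the helicity. If $B$ is not exact, Poincar\'e--Lefschetz duality gives a closed 1--form $A$, supported in the interior, with $\int_QA\wedge B\ne0$. Applying \eqref{eq:final} to its multiples shows that $f_B$ is constant. This proves (A) and (B).

For (C), repeat the argument with a class $[A_0]\in\Omega^1(Q)/d\Omega^0(Q)$ in place of the form $B=dA_0$. Apart from explicit additions of 1--forms, every operation above is either a pullback by an element of $\cD$ or a change of $B$ inside a ball. A change of the second kind has a primitive supported in the ball, unique up to an exact form, so it defines a change of $[A_0]$. By the Schauder estimates, if such changes of $B$ converge in $C^\alpha$, the corresponding classes converge in $C^{1,\alpha}$. For an isotopy supported in a ball the two descriptions agree. An isotopy whose velocity $v_t$ satisfies $i_{v_t}B=0$, as in Lemma~\ref{lem:moves}(A), fixes $[A_0]$ by Cartan's formula.

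Thus all the lemmas remain valid. For generic $dA_0$, formula \eqref{eq:final} now says that $I([A_0+A])$ depends only on
$$
c(dA_0,A)=\int_Q(A_0+A)\wedge d(A_0+A)-\int_QA_0\wedge dA_0 .
$$
Since $A$ is an arbitrary 1--form, (C) follows.
\end{proof}

\end{document}
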